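\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\pr}{pr}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\nn}{\mathfrak n}
\newcommand{\tp}[1]{{}^t#1}

\begin{document}
\title[Twisted Asai $L$-functions]{Holomorphy of Asai $L$-Functions of $\GL_n$ Twisted by Modular Forms}
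\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of totally real fields, and let $\pi$ be a cuspidal representation of $\GL_n(\A_E)$ that is spherical at one place above each real place of $F$. We prove, for every $n$, that the Asai $L$-function of $\pi$ twisted by a holomorphic newform is entire and satisfies the expected functional equation, under mild conditions on the level. The proof compares a Kuznetsov formula with sums over definite pencils of Hermitian forms.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

The Asai $L$-function of a cuspidal representation $\pi$ of $\GL_n$ over a quadratic extension $E/F$ has an integral representation due to Flicker \cite{Fli}. Its local theory was developed by Matringe \cite{Mat} and Beuzart-Plessis \cite{BP}, among others. Jo and Yadav \cite{JY} recently wrote the archimedean factor as a finite sum of local integrals, and so derived the analytic properties of the completed $L$-function from the integral representation alone.

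Functoriality predicts more: the Asai $L$-function should be a standard $L$-function of $\GL_{n^2}$ over $F$. By the converse theorem, this is a question about its twists by cusp forms. Twists by characters are covered by Flicker's integral, so the first further case is the twist by $\GL_2$, of degree $2n^2$. For $n=2$ this is a triple product $L$-function \cite{Gar,PSR}. For $n=3$ it occurs in the Langlands--Shahidi method for ${}^2E_6$ \cite{Sha}. For $n\geq4$ the Dynkin diagram that this method would require is affine or indefinite, and we know of no published proof even of meromorphic continuation for general $\pi$. A conjectural approach to higher triple products is proposed in \cite{GGHL}.

In this paper we prove that these $L$-functions are entire, in every rank, for a class of $\pi$ containing all Maass cusp forms over totally real fields.

We fix notation for the statements. Let $E/F$ be a quadratic extension of totally real number fields. Let $\pi$ be a unitary cuspidal representation of $\GL_n(\A_E)$ such that
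\begin{equation}\label{H}
\text{above each real place of $F$ there is a place of $E$ where $\pi$ is spherical.}
\end{equation}
Nothing is assumed at the other real places. For a unitary cuspidal representation $\tau$ of $\GL_2(\A_F)$, put
\[
L(s,\As\pi\times\tau)=\prod_vL(s,\As\pi_v\times\tau_v).
\]
The product is over all places of $F$. The $L$- and $\varepsilon$-factors are those of the tensor product of the Langlands parameters.

\begin{thm}\label{main1}
Let $n\geq1$ and assume \eqref{H}. Let $\tau$ be the base change to $F$ of a holomorphic newform of weight at least $2$ and level not divisible by $8$. Suppose that $\pi$ is unramified at the places dividing the level. Then $L(s,\As\pi\times\tau)$ is entire and bounded in vertical strips, and
\begin{equation}\label{FE}
L(s,\As\pi\times\tau)=\varepsilon(s,\As\pi\times\tau)\,L(1-s,\As\pi^\vee\times\tau^\vee).
\end{equation}
\end{thm}

We deduce this from Dieulefait's base change theorem \cite{Die} and the following criterion. For a finite extension $K/F$, let $\tau_K$ be the restricted tensor product of the local base changes of $\tau$. Call $v$ \emph{special} if it is finite and $\tau_v$ is a twist of the Steinberg representation. A supercuspidal representation of $\GL_2$ is \emph{primitive} if its parameter is not induced; this happens only in residual characteristic $2$.

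\begin{thm}\label{main2}
Assume \eqref{H}. Suppose that $\tau$ is in the discrete series at every real place and has no primitive component. Suppose also that $\tau_K$ is cuspidal automorphic for every totally real extension $K/F$ of degree at most $n$. Then
\[
\prod_{v\ \mathrm{not\ special}}L(s,\As\pi_v\times\tau_v)
\]
is entire and \eqref{FE} holds. If $\pi_v$ is unramified or tempered at each special place, then $L(s,\As\pi\times\tau)$ is entire and bounded in vertical strips.
\end{thm}

Condition \eqref{H} cannot simply be omitted. If $\pi$ is the base change of a holomorphic CM form, then $\As\pi$ contains another CM form, and a suitable twist has a pole. We do not treat twists by Maass forms or by $\GL_r$ with $r\geq3$, so automorphy of the Asai transfer remains open.

We outline the proof. Each $\tau_v$ comes from a character of a quadratic \'etale algebra $L_v$, although these algebras need not come from a number field. The local factor of $\As\pi\times\tau$ is then represented by a Flicker integral over $L_v$. We insert these integrals into the Kuznetsov formula for $\GL_n(\A_E)$. The geometric side is the first of $n$ sums $S_1,\dots,S_n$, where $S_m$ runs over pencils of forms in $m$ variables together with a linear form. The discriminant of a pencil defines an algebra $K$ of degree $m$. The terms with a given discriminant make up the Fourier expansion of a cusp form in $\tau_K^\vee$, and invariance of that form under the Weyl element turns $S_m$ into $S_{m+1}$. At $m=n$ the same step exchanges the data with their duals, which gives the functional equation. Condition \eqref{H} lets us realize the archimedean $L$-factor using only pencils that contain a positive definite form. For these, $K$ is \'etale and totally real, and no degenerate terms occur.

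Several ingredients are borrowed. The orbital integrals are variants of those of Jacquet--Rallis \cite{JR} and Liu \cite{Liu}. Induction by partial Fourier transforms appears in \cite{Jac03,Zh14,BP2}, and Zhang \cite{Zh21} uses the Weil representation over the field defined by a characteristic polynomial. Substituting the parameters of a cusp form for those of an Eisenstein series is Ikeda's idea \cite{Ike}. Functional equations were obtained from the Kuznetsov formula in low rank by Herman \cite{Her}; see also \cite{Sak}. The passage from local finite sums to the completed $L$-function follows \cite[\S7]{JY}.

Section~\ref{s2} collects notation and the local results we quote. Section~\ref{s3} treats pencils with a fixed discriminant, and Section~\ref{s4} proves the summation formula. Theorems~\ref{main2} and~\ref{main1} are proved in Sections~\ref{s5} and~\ref{s6}. Section~\ref{s7} gives applications.

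\section{Preliminaries}\label{s2}

\subsection{Basic notation}
Write $E=F(\epsilon)$ with $\epsilon^2\in F$, and let a bar denote the conjugation of $E/F$. Put $G_m=\GL_m$ and $e_m=(0,\dots,0,1)$. Let $N_m,T_m,P_m$ be the upper unipotent subgroup, the diagonal torus and the stabilizer of $e_m$. Let $w_n$ be the antidiagonal permutation matrix. For a column $y$ of length $m$, put $u_m(y)=\begin{psmallmatrix}1_m&y\\0&1\end{psmallmatrix}$. Smaller groups are embedded in $G_n$ in the upper left corner.

Fix a nontrivial character $\psi$ of $\A_F/F$ and set $\theta_0(a+\epsilon b)=\psi(b)$. An additive character defines a character of $N_n$ through the sum of the superdiagonal entries. Additive measures are self-dual, and integral points have volume $1$ at almost all places. The symbol $\cS$ denotes Schwartz--Bruhat functions. For an \'etale $F_v$-algebra $R$, the module is $|\cdot|_R$. For a matrix $x$ over $R$, we write $|x|$ for the largest absolute value of a component of an entry, and $\|x\|=\max(1,|x|,|x^{-1}|)$ when $x$ is invertible.

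For each real $v$, fix $\tilde v\mid v$ with $\pi_{\tilde v}$ spherical. After an imaginary shift of $s$, we may assume that $\pi$ is trivial on the diagonal subgroup $\R_{>0}$ of the archimedean center. The hypotheses of Theorem~\ref{main2} are in force through Section~\ref{s5}.

\subsection{The local components of $\tau$}
For each $v$, choose a quadratic \'etale algebra $L=L_v$ over $F_v$ and a character $\nu$ of $L^\times$ such that $\Ind_L^{F_v}\nu$ is the parameter of $\tau_v$ with its monodromy forgotten. We take $L=\C$ at real places, and $L=F_v\times F_v$ at finite places where $\tau_v$ is not supercuspidal. At special places, $\nu=(\mu|\cdot|^{1/2},\mu|\cdot|^{-1/2})$ with $\mu$ unitary.

Let $*$ be the involution of $L$, let $\eta_v$ be its quadratic character, and put $\psi_L=\psi\circ\tr_{L/F_v}$ and $\lambda_v=\varepsilon(\frac12,\eta_v,\psi)$. The restriction of $\nu$ to $F_v^\times$ is $\omega_{\tau_v}\eta_v$. The products $\eta=\prod\eta_v$ and $\lambda=\prod\lambda_v$ are finite. Note that $\eta$ is not trivial on $F^\times$.

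If $K/F_v$ is \'etale of degree $m$ and discriminant $\mathfrak d$, Deligne's formula for orthogonal root numbers \cite{Del} gives the Langlands constant
\begin{equation}\label{lambda}
\lambda_{K\otimes L/K}(\psi\circ\tr)=\lambda_v^m\eta_v(\mathfrak d).
\end{equation}

\subsection{Hermitian matrices and Bessel distributions}
Put $M=E_v\otimes L$ and $\theta(a+\epsilon b)=\psi_L(b)$ for $a,b\in L$. Write $g^\dagger=\tp{g^*}$ and
\[
\cX_m=\{A\in G_m(M):A^\dagger=A\},\qquad A[g]=g^\dagger Ag,\qquad (gf)(A)=f(A[g]).
\]
The space $\cX_m$ contains the symmetric matrices in $G_m(E_v)$. For real $v$, let $\cX_m^+$ be the open and closed subset on which $A_{\tilde v}$ is positive definite.

For $f\in\cS(\cX_n)$, $\varphi\in\cS(G_n(E_v))$ and $t\in T_n(E_v)$, set
\begin{gather*}
\Omega(f,t)=\int_{N_n(M)}f(t[u])\theta(u)\,du,\qquad
\Omega(\varphi,t)=\int_{N_n(E_v)^2}\varphi(\tp{u_1}tu_2)\theta_0(u_1u_2)\,du_1du_2,\\
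\kappa_v(t)=\prod_{j=1}^{n-1}\eta_v\bigl(\Nm_{E/F}(t_1\cdots t_j)\bigr).
\end{gather*}
We say that $\varphi$ \emph{matches} $f$ if $\Omega(\varphi,t)=\kappa_v(t)\Omega(f,t)$ for all $t$.

Let $\sigma$ be an irreducible unitary generic representation of $G_n(E_v)$. Its base change $\sigma_M$ is irreducible and generic. Its Bessel distribution $B_\sigma\neq0$ is characterized up to a scalar by two conditions: $B_\sigma(\varphi(\tp u\,\cdot))=\theta_0(u)^{-1}B_\sigma(\varphi)$ for $u\in N_n(E_v)$, and $g\mapsto B_\sigma(\varphi(\cdot\,g))$ lies in the Whittaker model $\cW(\sigma,\theta_0^{-1})$.

\begin{thm}\label{FLO}
\begin{enumerate}
\item Every $f$ is matched by some $\varphi$, and conversely.
\item There is a continuous $G_n(M)$-equivariant surjection $f\mapsto W_f^\sigma$ from $\cS(\cX_n)$ onto $\cW(\sigma_M,\theta^{-1})$ such that $W_f^\sigma(1)=B_\sigma(\varphi)$ whenever $\varphi$ matches $f$.
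\item If $v$ is real and $\sigma_{\tilde v}$ is spherical, this map is surjective on $\cS(\cX_n^+)$.
\end{enumerate}
\end{thm}

Part (1) is due to Jacquet \cite{Jac03} and Aizenbud--Gourevitch \cite{AG}. Parts (2) and (3) are the Bessel identity and the nonvanishing theorem of Feigon--Lapid--Offen \cite[\S\S3,~12]{FLO}; see also \cite{LO} for (3). Surjectivity follows from nonvanishing by irreducibility. When $M$ is split over $E_v$, we have $\cX_n\cong G_n(E_v)$, and (2) says that $B_\sigma(\varphi)$ depends only on $\Omega(\varphi,\cdot)$.

By taking completed tensor products, the theorem also holds for all real places together. The Cholesky decomposition is a Nash diffeomorphism. So if $f\in\cS(\cX_n^+)$, we may choose the matching function to vanish at every matrix with a zero leading principal minor at $\tilde v$.

For finite $v$, we use two more standard facts.
\begin{itemize}
\item[(B1)] If $B_\sigma(\varphi)=0$ for all tempered $\sigma$, then $\Omega(\varphi,\cdot)=0$. Indeed, on each Bernstein component the Whittaker coinvariants of the Gelfand--Graev representation are free of rank one over the center \cite{BH,Hel}, and the tempered points are Zariski dense.
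\item[(B2)] $B_\sigma$ is nonzero on the open cell $\tp{N_n}T_nN_n$ \cite[\S2]{FLO}.
\end{itemize}

\subsection{Flicker integrals and their functional equations}
Put $\chi_r(h)=\nu(\det h)|\det h|_L^r$. For $W\in\cW(\sigma_M,\theta^{-1})$ and $\Phi\in\cS(L^n)$, set
\[
I(s,W,\Phi,\nu)=\int_{N_n(L)\backslash G_n(L)}W(h)\Phi(e_nh)\chi_s(h)\,dh.
\]
This is a Rankin--Selberg integral if $M$ is split over $L$. Let $\widetilde W(g)=W(w_n\tp{g^{-1}})$, and let $\Phi^\vee$ be the Fourier transform of $\Phi$ with respect to $\psi_L^{-1}$.

\begin{prop}\label{local}
The integral converges for $\operatorname{Re}s\gg0$, and its quotient by $L(s,\As\sigma\otimes\Ind\nu)$ is entire. If $v$ is not special, $L(s,\As\sigma\times\tau_v)$ is a finite sum of such integrals. For unramified data the integral equals this factor. Moreover,
\begin{equation}\label{localFE}
I(1-s,\widetilde W,\Phi^\vee,\nu^{-1})=C_v(s)\,\eta_v(-1)^{\binom n2}\lambda_v^{n^2}\,\gamma(s,\As\sigma\times\tau_v,\psi^{-1})\,I(s,W,\Phi,\nu),
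\end{equation}
where, with $\delta=(2\epsilon)^{-1}$,
\[
C_v(s)=\omega_\sigma(\delta)^{2n-2}\bigl(\omega_{\tau_v}(-\delta^2)\,\eta_{E_v/F_v}(-1)\,|\delta|_{E_v}^{2s-1}\bigr)^{\binom n2}.
\]
In particular, $\prod_vC_v(s)=1$ when $\sigma=\pi_v$ for all $v$.
\end{prop}

\begin{proof}
The first three assertions are in \cite{JPSS,Jac09,Fli,Mat,BP}. For \eqref{localFE}, apply \cite[Theorem~1]{BP}, or its split case, to the twist of $\sigma_M$ by an extension of $\nu$ to $M^\times$. The resulting factor is
\[
\omega_{\sigma_M}(\delta)^{n-1}\bigl(\nu(-\delta^2)\,|\delta|_M^{s-1/2}\lambda_{M/L}^{-1}\bigr)^{\binom n2}\gamma(s,\As\sigma_M\otimes\nu,\psi_L^{-1}).
\]
By \eqref{lambda}, $\lambda_{M/L}=\eta_{E_v/F_v}(-1)\eta_v(\epsilon^2)$. Inducing from $L$ to $F_v$ turns the last factor into $\lambda_v^{n^2}\gamma(s,\As\sigma\times\tau_v,\psi^{-1})$.
\end{proof}

\section{Pencils of Hermitian Forms}\label{s3}

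\subsection{Regular pairs}
An element $A\in\cX_m$ is a pencil of Hermitian forms over $L$. Put $Y_A=A^{-1}\bar A$ and let $p_A$ be its characteristic polynomial. Then
\[
Y_A\bar Y_A=1,\qquad AY_A=Y_A^\dagger A,\qquad Y_{A[h]}=h^{-1}Y_Ah\quad(h\in G_m(L)).
\]
We call $A$ \emph{separable} if $p_A$ is. The group $G_m$ acts on pairs, with $c$ a column and $\xi$ a row, by $(A,c)h=(A[h],h^{-1}c)$ and $(A,\xi)h=(A[h],\xi h)$.

Now let $A\in G_m(E)$ be symmetric, let $Y=Y_A$, and let $c,\xi$ have entries in $F$. Define
\begin{align*}
\Delta^+(A,c)&=\epsilon^{\binom m2}(\det A)^{m-1}\det(c,Yc,\dots,Y^{m-1}c),\\
\Delta^-(A,\xi)&=\epsilon^{\binom m2}(\det A)^{m-1}\det(\xi;\xi Y;\dots;\xi Y^{m-1}).
\end{align*}
Both lie in $F$, because $\bar Y=Y^{-1}$. A pair is \emph{regular} if its $\Delta^\pm$ is nonzero. An element $\gamma\in G_m(F)$ multiplies $\Delta^\pm$ by $(\det\gamma)^{2m-2\mp1}$. Since $Y_{A^{-1}}=\tp{Y^{-1}}$, we also have
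\begin{equation}\label{inverse}
\Delta^+(A,c)=(-1)^{\binom m2}\Nm_{E/F}(\det A)^{m-1}\Delta^-(A^{-1},\tp c).
\end{equation}
Everything in this subsection holds equally over $F_v$.

\begin{lemma}\label{chart}
The map $((A,c),t)\mapsto(\diag(A,t)[u_m(\epsilon c)],e_{m+1})$ gives a bijection
\[
\bigl(\{(A,c)\}/G_m(F)\bigr)\times E^\times\longrightarrow\{(A',\xi):\xi\neq0,\ A'|_{\ker\xi}\text{ nondegenerate}\}/G_{m+1}(F),
\]
and
\[
\Delta^-\bigl(\diag(A,t)[u_m(\epsilon c)],e_{m+1}\bigr)=(2\epsilon^2)^m\Nm_{E/F}(\det A)\,\Delta^+(A,c).
\]
\end{lemma}

\begin{proof}
Move $\xi$ to $e_{m+1}$ and complete the square, so that $A'=\diag(A,t)[u_m(y)]$ with $y\in E^m$. The unipotent part of $P_{m+1}(F)$ translates $y$ by $F^m$. This gives the bijection.

Conjugation by $u_m(\epsilon c)$ fixes $e_{m+1}$. It carries $Y_{A'}$ to a matrix with upper left block $Y=Y_A$ and lower left block $b=-2\epsilon t^{-1}\tp c\,\bar A$. The determinant in $\Delta^-$ is therefore $(-1)^m\det(b;bY;\dots;bY^{m-1})$. Since $bY^j=-2\epsilon t^{-1}\tp{(Y^jc)}\bar A$, it equals $(2\epsilon/t)^m\det\bar A\,\det(c,\dots,Y^{m-1}c)$.
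\end{proof}

Let $A_0$ be symmetric and separable, and let $K$ be the centralizer of $Y=Y_{A_0}$ in $M_m(F)$. The algebra $E[Y]$ is stable under conjugation, so $K\otimes E=E[Y]$. Hence $K$ is \'etale of degree $m$, and we may identify $F^m$ with $K$ as a $K$-module.

By Hilbert's Theorem 90, every symmetric $A$ with $p_A=p_{A_0}$ can be moved by $G_m(F)$ so that $Y_A=Y$. Then $A_0^{-1}A$ commutes with $Y$ and is fixed by conjugation, so $A=A_0\beta$ with $\beta\in K^\times$. Thus the orbits of regular pairs with $p_A=p_{A_0}$ have the unique representatives
\[
(A_0\beta,1)\quad\text{and}\quad(A_0\beta,\tr),\qquad\beta\in K^\times,
\]
where $\tr=\tr_{K/F}$. If $\mathfrak d$ is the determinant of the trace form on $F^m=K$, then
\begin{equation}\label{deltas}
\Delta^+(A_0\beta,1)=\Nm(\beta)^{m-1}\Delta^+(A_0,1),\qquad\Delta^-(A_0\beta,\tr)=\mathfrak d\,\Delta^+(A_0\beta,1).
\end{equation}

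\subsection{Orbital integrals}
Fix $v$. For $\Psi\in\cS(\cX_m\times L^m)$, $r\in\R$, and regular symmetric pairs over $F_v$, set
\begin{align*}
O^+_r(\Psi;A,c)&=\int_{G_m(L)}\Psi(A[h],h^{-1}c)\chi_r(h)\,dh,\\
O^-_r(\Psi;A,\xi)&=\int_{G_m(L)}\Psi(A[h],\xi h)\chi_r(h)\,dh.
\end{align*}
These converge, because $h$ can be recovered from the translated basis $(Y^jc)$ or $(\xi Y^j)$. Put
\[
\widehat\Psi(A,\xi)=\int_{L^m}\Psi(A,c)\psi_L(\xi c)\,dc.
\]
We shall compare $O_r^+(\Psi)$ with $O^-_{r+1}(\widehat\Psi)$. Since $|\det A[h]|_{E_v}=|\det A|_{E_v}|\det h|_L^2$, multiplying $\Psi$ by a power of $|\det A|_{E_v}$ reduces the comparison to $r=-\frac12$.

At a special place, we call $O_r^\pm(\Psi)$ \emph{admissible} if $O_r^\pm(\Psi;A,\cdot)$ is bounded near every point of $F_v^m$, for each separable symmetric $A$. At other places every orbital integral is called admissible.

\begin{lemma}\label{kirillov}
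The integral $O^+_{-1/2}(\Psi)$ is admissible if and only if $O^-_{1/2}(\widehat\Psi)$ is. Assume this holds. Let $A_0,K,\mathfrak d$ be as above over $F_v$, with $K\cong\R^m$ if $v$ is real. Then there is $W\in\cW(\tau^\vee_{v,K},\psi\circ\tr)$ such that, for $\beta\in K^\times$,
\begin{align*}
\eta_v(\Nm\beta)^{m-1}O^+_{-1/2}(\Psi;A_0\beta,1)&=W\begin{psmallmatrix}\beta&0\\0&1\end{psmallmatrix},\\
\eta_v(\Nm\beta)^{m-1}O^-_{1/2}(\widehat\Psi;A_0\beta,\tr)&=\frac{\eta_v(\mathfrak d)}{|\mathfrak d|_{F_v}\lambda_v^m}\,W\Bigl(\begin{psmallmatrix}1&0\\0&\beta\end{psmallmatrix}\begin{psmallmatrix}0&1\\-1&0\end{psmallmatrix}\Bigr).
\end{align*}
\end{lemma}

\begin{proof}
Call the two left sides $a^+(\beta)$ and $a^-(\beta)$. Put $K'=K\otimes L=L^m$ and $\nu'=\nu\circ\Nm_{K'/L}$. We have $(A_0\beta)[z]=A_0\beta zz^*$ for $z\in K'^\times$. The $G_m(L)$-orbit of $A_0\beta$ is closed, with stabilizer $T=\{z:zz^*=1\}$.

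Choose a smooth function $j$ on $G_m(L)$, with support proper over $T\backslash G_m(L)$, such that $\int_Tj(xh)\,dx=1$. At a real place $T$ is compact and we take $j$ constant. For $\beta_0$ in a set of representatives of $K^\times/\Nm K'^\times$, put
\[
\phi_{\beta_0}(z)=\eta_v(\Nm\beta_0)^{m-1}\int_{G_m(L)}\Psi\bigl((A_0\beta_0)[h],h^{-1}z\bigr)\chi_{-1/2}(h)j(h)\,dh.
\]
This is a Schwartz function on $K'$. With $\widehat\phi$ the self-dual Fourier transform on $K'$, a change of variables gives
\begin{align*}
a^+(\beta_0zz^*)&=|z|_{K'}^{1/2}\int_T\phi_{\beta_0}(xz)\,\nu'(xz)^{-1}dx,\\
a^-(\beta_0(zz^*)^{-1})&=|\mathfrak d|_{F_v}^{-1}|z|_{K'}^{1/2}\int_T\widehat\phi_{\beta_0}(xz)\,\nu'(xz)\,dx.
\end{align*}
If $v$ is not special, the first formula is the construction of the Kirillov model of $\tau^\vee_{v,K}$ by the Weil representation \cite[\S\S1,~3--5]{JL}. So it defines $W$.

If $v$ is special, it gives the Kirillov space of the reducible principal series. As a field component $\beta_i$ tends to $0$, the function $a^+$ has the form $\mu(\Nm\beta_i)^{-1}(a_i|\beta_i|+b_i)$, with $a_i,b_i$ depending on the other components. It lies in the Kirillov model of $\tau^\vee_{v,K}$ exactly when all $b_i$ vanish. For $z\in K^\times$ we have $|O^+_{-1/2}(\Psi;A_0\beta,z)|=|z|_K^{-1}|a^+(\beta z^2)|$, so this vanishing is admissibility. The same applies to $\beta\mapsto a^-(\beta^{-1})$ and $\tau_{v,K}$.

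The Mellin transforms of $a^\pm$ against a character $\omega$ of $K^\times$ are sums of Tate integrals over $K'$. By Tate's functional equation, that of $a^-$ is that of $a^+$ multiplied by
\[
|\mathfrak d|_{F_v}^{-1}\gamma\bigl(\tfrac12,\nu'^{-1}\cdot\omega\circ\Nm,\psi\circ\tr\bigr)=|\mathfrak d|_{F_v}^{-1}\lambda_{K'/K}^{-1}\,\gamma\bigl(\tfrac12,\tau^\vee_{v,K}\otimes\omega,\psi\circ\tr\bigr).
\]
The local functional equation for $\GL_2$ and \eqref{lambda} now give the second identity. In particular, $a^-$ is admissible if $a^+$ is. The converse is symmetric.
\end{proof}

\subsection{Summation over one discriminant}
Let $\Psi=\bigotimes\Psi_v$, where $\Psi_v$ is the characteristic function of the integral points for almost all $v$. Assume that $\Psi_v$ is supported on $\cX_m^+\times L^m$ for real $v$. Write $O_r^\pm(\Psi)=\prod_vO^\pm_r(\Psi_v)$ on rational regular pairs. For $\gamma\in G_m(F)$ we have $\prod_v\chi_r(\gamma)=\eta(\det\gamma)$. Hence $\eta(\Delta^\pm)O_r^\pm(\Psi)$ is $G_m(F)$-invariant.

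\begin{prop}[Summation for pencils]\label{voronoi}
Suppose that every $O_r^+(\Psi_v)$ is admissible. For every polynomial $p$,
\[
\sum_{(A,c):\,p_A=p}\eta(\Delta^+(A,c))\,O^+_r(\Psi;A,c)=\lambda^m\sum_{(A,\xi):\,p_A=p}\eta(\Delta^-(A,\xi))\,O^-_{r+1}(\widehat\Psi;A,\xi),
\]
where the sums run over $G_m(F)$-orbits of regular pairs.
\end{prop}

\begin{proof}
By the product formula we may take $r=-\frac12$. Suppose that some term, with matrix $A_0$, is nonzero. Then $A_0$ is positive definite at every $\tilde v$, so $Y_{A_0}$ is diagonalizable over $\R$ there. As $Y_{A_0}$ has a cyclic vector or covector, $p$ is separable. Thus $K$ is a product of totally real fields of degree at most $m\leq n$.

Lemma~\ref{kirillov} gives local Whittaker functions $W_v$. Almost all of them are normalized spherical functions, since $\phi_1$ is then the characteristic function of the integers. Their product is the Whittaker function of a cusp form in $\tau_K^\vee$. By \eqref{deltas}, the two sides are $\eta(\Delta^+(A_0,1))$ times the Fourier expansions of this form at $1$ and at $\begin{psmallmatrix}0&1\\-1&0\end{psmallmatrix}$. These values are equal.
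\end{proof}

\section{The Summation Formula}\label{s4}

\subsection{Partial Kloosterman integrals}
For each $v$, let $\Psi_v\in\cS(\cX_n\times L^n)$ be a finite sum of functions $f\otimes\Phi$. Assume it is the characteristic function of the integral points for almost all $v$. We often drop the index $v$.

For $1\leq m\leq n$, let $U_m\subset N_n$ consist of the matrices whose upper left $m\times m$ block is the identity. For $x=\diag(A,t)$, with $A\in\cX_m$ and $t=(t_{m+1},\dots,t_n)\in(E_v^\times)^{n-m}$, define
\[
J_m(x,g)=\chi_{1/2}(g)\int_{U_m(M)}\Psi(x[ug],e_ng)\theta(u)\,du,\qquad
\cO_m(x)=\int_{U_m(L)\backslash G_n(L)}J_m(x,g)\,dg.
\]
Thus $\cO_n(A)=O^-_{1/2}(\Psi;A,e_n)$. For $\Psi=f\otimes\Phi$, the other extreme is
\begin{equation}\label{O1}
\cO_1(t)=\int_{N_n(L)\backslash G_n(L)}\Omega(gf,t)\Phi(e_ng)\chi_{1/2}(g)\,dg.
\end{equation}

We use Iwasawa coordinates $g=\diag(h,a)k$, where $h\in G_m(L)$, $a=(a_{m+1},\dots,a_n)$, and $k$ lies in the standard maximal compact subgroup. The quotient measure is $\delta_m(h,a)^{-1}dh\,da\,dk$, with $\delta_m$ the modular character. For $m<n$, put
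\[
\Psi_{m,t}(A,c)=\int_{L^m}\iint J_{m+1}\bigl(\diag(A,t)[u_m(b+\epsilon c)],\diag(1_m,a)k\bigr)\,\delta_m(1,a)^{-1}da\,dk\,db.
\]

For $x=\diag(A,t)$, set $d_j=(t_j\cdots t_n)^{-1}$ and $d=\Nm_{E/F}d_{m+1}$, with $d=1$ if $m=n$. Let $\inv(x)$ be the tuple formed by $d_{m+1},\dots,d_n$, the coefficients of $d^{B_0}p_A$, and the numbers $d^{B_0}e_mY_A^jA^{-1}\tp{e_m}$ for $0\leq j<m$. Here $B_0$ is a large integer depending only on $n$.

Below, $C$ denotes a constant equal to $1$ for almost all $v$, and $B$ an exponent independent of $v$. We write $X\prec R$ for $X\leq CR^B$. At a finite place, $\rho$ is the characteristic function of $[0,C]$. At a real place, $\rho(R)=(1+R)^{-N}$, where $N$ is arbitrary and only $C$ depends on $N$.

\begin{lemma}\label{estimates}
\begin{enumerate}
\item We have $\Psi_{m,t}\in\cS(\cX_m\times L^m)$. For rational $t$, it is the characteristic function of the integral points for almost all $v$.
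\item If $A$ is symmetric and $(A,e_m)$ is regular, the integral defining $\cO_m(x)$ converges absolutely, and
\[
|\cO_m(x)|\leq C\max\bigl(\|x\|,|\Delta^-(A,e_m)|^{-1}\bigr)^B\rho(|\inv(x)|).
\]
For rational $x$, it equals $1$ for almost all $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
With the convention $a_{n+1}=1$, put
\[
R=\max\bigl(\|x[ug]\|,\,|e_mh/a_{m+1}|,\,|a_{m+1}/a_{m+2}|,\dots,|a_n|\bigr).
\]
Translating the first variable of $\Psi$ by $k^{-1}u'k$, with $u'\in U_m(M)$, multiplies $J_m(x,g)$ by $\theta(\diag(h,a)u'\diag(h,a)^{-1})^{-1}$. Differentiate in $u'$ at real places, and use invariance under small $u'$ at finite places. Together with the decay of $\Psi$, this gives
\begin{equation}\label{gauge}
|J_m(x,g)|\leq C|\chi_{1/2}(g)|\int_{U_m(M)}\rho(R)\,du.
\end{equation}
The matrix $x_0=x[u\diag(h,a)]$ has upper left block $A[h]$. The minor of $x_0^{-1}$ on the indices $j,\dots,n$ is $d_j/\Nm_{L/F_v}(a_j\cdots a_n)$. Therefore
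\begin{equation}\label{bounds}
|a_j|,\quad|e_mh|,\quad|A[h]|,\quad|d_j|,\quad|d\,a_j^{-1}|,\quad|d\,A[h]^{-1}|\ \prec\ R.
\end{equation}

For (2), the entries of $\inv(x)$ can be computed from the $d_j$ and the pair $(A[h],e_mh)$. Hence $|\inv(x)|\prec R$. Let $H$ be the maximum in the statement. The rows $e_mY_A^j$ form a basis, and $e_mY_A^jh=(e_mh)Y_{A[h]}^j$. Also $\Nm\det h=\det A[h]/\det A$. So \eqref{bounds} gives $\|h\|,\|a\|\prec RH$. Gaussian elimination applied to $x_0$ then gives $\|u\|\prec RH$.

The set of $(u,h,a)$ of norm at most $X$ has volume $\prec X$, and $|\chi_{1/2}|\delta_m^{-1}\prec X$ on it. Integrating \eqref{gauge} proves the bound. If $C=H=1$, only integral points contribute, and the integral is $1$.

For (1), apply \eqref{gauge} and \eqref{bounds} at level $m+1$, with $\diag(A,t_{m+1})[u_m(y)]$ in place of $A$ and with $h=\diag(1_m,a_{m+1})$. We obtain successively that $\|a\|$, $\|A\|$, $|y|$ and $\|u\|$ are $\prec R$, with constants depending on $t$. So the integral over $(a,k)$ converges absolutely and is rapidly decreasing in $(A,y)$. At finite places it is locally constant with compact support.

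The group $P_{m+1}(M)$ has open orbits on the space of $(A,y)$, and it normalizes $(U_{m+1}(M),\theta)$. Its Lie algebra therefore acts through derivatives of $\Psi$ with coefficients polynomial in $a^{\pm1}$. Hence the derivatives obey the same bounds. The last assertion of (1) follows as in (2).
\end{proof}

\begin{lemma}\label{recursion}
Let $m<n$ and $r=n-m-\frac12$. At regular pairs,
\begin{align*}
\cO_{m+1}\bigl(\diag(A,t)[u_m(\epsilon c)]\bigr)&=O^+_r(\Psi_{m,t};A,c),\\
\cO_m(\diag(A,t))&=O^-_{r+1}(\widehat\Psi_{m,t};A,e_m).
\end{align*}
\end{lemma}

\begin{proof}
Conjugating $u$ shows that, for $p\in P_{m+1}(L)$,
\[
J_{m+1}(x,pg)=\chi_{1/2}(p)|\det p|_L^{2(n-m-1)}J_{m+1}(x[p],g).
\]
In the coordinates $hu_m(b)\diag(1_m,a)k$, with $h\in G_m(L)$, the measure on $U_{m+1}(L)\backslash G_n(L)$ is $|\det h|_L^{-(n-m-1)}\delta_m(1,a)^{-1}dh\,db\,da\,dk$. This gives the first identity.

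For the second, factor $U_m=u_m(M^m)U_{m+1}$ to obtain
\[
J_m(x,hg)=\chi_{1/2}(h)|\det h|_L^{2(n-m)}\int_{M^m}J_{m+1}\bigl(x[hu_m(y)],g\bigr)\theta(e_mhy)\,dy.
\]
Now use $\theta(e_mh(b+\epsilon c))=\psi_L(e_mhc)$ and $\delta_m(h,1)=|\det h|_L^{n-m}$. The interchanges of integration are justified by the proof of Lemma~\ref{estimates}.
\end{proof}

\subsection{Special places}

\begin{lemma}\label{special}
Let $v$ be special.
\begin{enumerate}
\item If $O^-_{1/2}(\Psi)$ is admissible, so is every $O^+_{n-m-1/2}(\Psi_{m,t})$.
\item Every $\phi\in C_c^\infty(T_n(E_v))$ equals $\cO_1$ for some $\Psi$ with $O^-_{1/2}(\Psi)$ admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\phi_{\beta_0}$ in the proof of Lemma~\ref{kirillov} do not change when $A_0$ is replaced by $A_0y$, with $y\in(K\otimes E_v)^\times$ close to $1$. The matrices $(A_0y)[\gamma]$, with $\gamma\in G_m(F_v)$ close to $1$, fill a neighborhood of $A_0$. The germs described in that proof therefore show the following, also for locally constant families of test functions.

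An admissible integral is bounded, jointly in all variables, near each pair with separable matrix. A nonadmissible integral is unbounded near some orthogonal sum $(A_1,0)\oplus(A_2,z)$, and remains so after any small change of $(A_2,z)$. Here $z$ is a column or row, and $A_2$ may have size $0$.

The map in Lemma~\ref{chart} commutes with adding $(A_1,0)$. A small change of the second summand and of $t$ puts such a point in the domain or image of this map, with both matrices separable. The only exception is $\xi=0$ on the larger side. Suppose then that $O^+$ in size $m$ and $O^-$ in size $m+1$ correspond under this map. If $O^-$ is admissible, so is $O^+$ for every $t$. The converse holds provided $O^-$ vanishes near $\xi=0$. Part (1) follows by descending induction from Lemmas~\ref{kirillov} and~\ref{recursion}.

For (2) we ascend, carrying the remaining $t_j$ as compactly supported parameters. Let $\Psi^+\in C_c^\infty(\cX_m\times L^m\times E_v^\times)$. For $\xi$ in a small compact open neighborhood of $e_{m+1}$, let $g_\xi$ be the identity matrix with its last row replaced by $\xi$. Define
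\[
\Psi^-\bigl(\diag(A,t)[u_m(b+\epsilon c)g_\xi],\xi\bigr)=\Psi^+(A,c,t)
\]
for such $\xi$ and integral $b\in L^m$, and put $\Psi^-=0$ elsewhere. Up to a positive constant, which we absorb, $O_r^-(\Psi^-)$ corresponds to $O_r^+(\Psi^+)$. It vanishes near $\xi=0$, because the invariant $\xi A'^{-1}\tp\xi=t^{-1}$ of a pair $(A',\xi)$ in its support lies in a compact subset of $E_v^\times$.

Start with $m=0$ and $\Psi^+=\phi$, and alternate this construction with the inverse Fourier transform. We reach a function $\Psi$ in size $n$, and all the orbital integrals along the way are admissible. By Lemmas~\ref{kirillov} and~\ref{recursion} and continuity on the regular set, $\cO_{m+1}$ determines $\cO_m$ by the same rule that relates the constructed integrals. Hence $\cO_1=\phi$.
\end{proof}

\subsection{The global identity}
Call $\Psi=\bigotimes\Psi_v$ \emph{suitable} if $\Psi_v$ is supported on $\cX_n^+\times L^n$ at real places and $O^-_{1/2}(\Psi_v)$ is admissible at special places. For $\Psi_v=f\otimes\Phi$, and then by linearity, define
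\begin{align*}
\mathcal K_v(t)&=\kappa_v(t)\,\cO_1(t),\\
\mathcal K'_v(t)&=\kappa_v(t)\int_{N_n(L)\backslash G_n(L)}\Omega(w_n\tp{g^{-1}}f,t)\,\Phi^\vee(e_ng)\,\nu(\det g)^{-1}|\det g|_L^{1/2}dg.
\end{align*}

\begin{thm}\label{sum}
For suitable $\Psi$, we have the identity of absolutely convergent sums
\[
\sum_{t\in T_n(E)}\prod_v\mathcal K_v'(t)=\eta(-1)^{\binom n2}\lambda^{n^2}\sum_{t\in T_n(E)}\prod_v\mathcal K_v(t).
\]
\end{thm}

\begin{proof}
Let $x=\diag(A,t)$ run over the $P_m(F)$-orbits of rational points with $A$ symmetric and $(A,e_m)$ regular. Write $\det_jx$ for the $j$-th leading principal minor, and put
\[
S_m=\sum_x\eta\Bigl(\Delta^-(A,e_m)\prod_{j=m}^{n-1}\Nm_{E/F}{\det}_jx\Bigr)\prod_v\cO_{m,v}(x).
\]
Then $S_1=\sum_t\prod_v\mathcal K_v(t)$.

We first prove absolute convergence. The tuple $\inv(x)$ determines the orbit. Indeed, $p_A$ determines $(Y_A,e_m)$ up to a unique change of basis, which is therefore $F$-rational. The remaining entries give the Gram matrix of $A^{-1}$ in the basis $e_mY_A^j$.

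The group $P_m$ acts freely and its torsors are Zariski locally trivial. So $\inv$ has an $F$-rational section over each piece of a finite stratification of its image. Each orbit thus has a representative whose height is bounded by a fixed power of the height of $\inv(x)$. By Lemma~\ref{estimates}(2), the nonzero terms have $\inv(x)$ in a fixed lattice and decay faster than any power of its size.

In a nonzero term, $x$ is positive definite at each $\tilde v$, so all its leading principal minors are nonzero. Lemma~\ref{chart} therefore parametrizes every nonzero term of $S_{m+1}$. Rewrite these terms by the first identity of Lemma~\ref{recursion}, and group them according to $t$ and $p_A$. The factors $\eta(\Nm_{E/F}\det_jx)$ are constant on each group, because $\det(A_0\beta)\in F^\times\det A_0$. Proposition~\ref{voronoi} applies to $\bigotimes_v\Psi_{m,t}$ by Lemmas~\ref{estimates} and~\ref{special}. With the second identity of Lemma~\ref{recursion}, it gives $S_{m+1}=(\eta(2\epsilon^2)\lambda)^mS_m$. Hence
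\begin{equation}\label{chain}
S_n=\bigl(\eta(2\epsilon^2)\lambda\bigr)^{\binom n2}S_1.
\end{equation}

Put $f^\vee(A)=\eta_v(\Nm_{E/F}\det A)^{n-1}f(\tp{A^{-1}})$. Form the sums $S_m^\vee$ from $f^\vee\otimes\Phi^\vee$, $\tau^\vee$, $\nu^{-1}$ and $\psi^{-1}$. The substitution $h\mapsto\tp{h^{-1}}$ gives
\[
O^+_{-1/2}(f\otimes\Phi^\vee;A,c)=\eta_v(\Nm_{E/F}\det A)^{n-1}\,O^-_{1/2}(f^\vee\otimes\Phi^\vee;A^{-1},\tp c),
\]
where the right side is formed with $\nu^{-1}$. The Fourier transform of $f\otimes\Phi^\vee$ is $f\otimes\Phi$. So the dual data are suitable, by Lemma~\ref{kirillov}. Proposition~\ref{voronoi} with $m=n$ and \eqref{inverse} give
\[
S_n^\vee=\eta(-1)^{\binom n2}\lambda^nS_n.
\]
For the dual data, \eqref{chain} holds with $\lambda^{-1}$ in place of $\lambda$. Therefore $S_1^\vee=\eta(-1)^{\binom n2}\lambda^{n^2}S_1$.

Finally, substitute $t\mapsto w_nt^{-1}w_n$ and $u\mapsto w_n\tp{u^{-1}}w_n$ in \eqref{O1}. Since $\kappa_v(w_nt^{-1}w_n)=\kappa_v(t)\eta_v(\Nm_{E/F}\det t)^{n-1}$, we find $S_1^\vee=\sum_t\prod_v\mathcal K'_v(t)$.
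\end{proof}

\section{Proof of Theorem \ref{main2}}\label{s5}

In this section $|\det|$ is the module over $E_v$ or $\A_E$. For a function $f$ or $\varphi$, a subscript $s$ denotes multiplication by $|\det|^{-s/2}$. For $\Psi_v=f\otimes\Phi$, and then by linearity, put
\[
Z^\sigma(s)=I\bigl(\tfrac12+s,W^\sigma_{f_s},\Phi,\nu\bigr),\qquad
Z'^\sigma(s)=I\bigl(\tfrac12-s,\widetilde W^\sigma_{f_s},\Phi^\vee,\nu^{-1}\bigr).
\]
When $\sigma=\pi_v$ we write $Z_v$ and $Z_v'$. We first express $\mathcal K_v$ and $\mathcal K_v'$ through test functions on $G_n(E_v)$.

Let $v$ be finite, with residue field of order $q$. Define $D(\sigma)=L(\frac12,\As\sigma\times\tau_v)^{-1}$, with all monodromy forgotten. This is an element of the Bernstein center, which acts on test functions through right translation. Expand $D^{-1}=\sum_{j\geq0}c_j$, where $c_j(\sigma\otimes|\det|^{s/2})=q^{-js}c_j(\sigma)$. Define $D'$ and $c_j'$ in the same way from $\sigma^\vee$ and $\tau_v^\vee$, with $q^{js}$ in place of $q^{-js}$. On the unitary dual, $|c_j|$ and $|c'_j|$ are at most $q^{Bj}$.

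\begin{lemma}\label{finite}
For finite $v$ there are $\varphi,\varphi'\in\cS(G_n(E_v))$ such that
\[
\mathcal K_v(t)=\sum_j\Omega(c_j\varphi,t),\qquad Z_v(s)=B_{\pi_v}(\varphi_s)\sum_jc_j(\pi_v)q^{-js}\quad(\operatorname{Re}s\gg0),
\]
and likewise for $\mathcal K_v'$ and $Z_v'$, with $\varphi'$, $c'_j$ and $q^{js}$, for $\operatorname{Re}s\ll0$.

Suppose the data are unramified and $L$ is split, so that $\cX_n=G_n(E_v)$. If $f$ is replaced by $zf$, with $z$ a spherical Hecke operator, we may take $\varphi=\varphi'=zf$.
\end{lemma}

\begin{proof}
By \eqref{gauge}, the integral \eqref{O1} is a finite sum on each set $|\det t|=q^i$, and vanishes for $i\ll0$. By Theorem~\ref{FLO} there are $\varphi^{(i)}$, supported on $|\det|=q^i$, with
\[
\mathcal K_v(t)=\sum_i\Omega(\varphi^{(i)},t),\qquad Z^\sigma(s)=\sum_iB_\sigma(\varphi^{(i)})q^{-is/2}.
\]
Only finitely many Bernstein components contribute, because $\sigma_M$ must have a vector fixed by a given compact open subgroup.

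By Proposition~\ref{local}, $D(\sigma\otimes|\det|^{s/2})Z^\sigma(s)$ is a Laurent polynomial in $q^{-s/2}$. Its degrees are bounded below uniformly in $\sigma$. By \eqref{localFE}, it equals $D'(\sigma\otimes|\det|^{s/2})Z'^\sigma(s)$ times a monomial whose degree is constant on each component. So its degrees are also uniformly bounded above.

Thus all but finitely many homogeneous parts of the formal series $D\sum_i\varphi^{(i)}$ are killed by every $B_\sigma$. Let $\varphi$ be the sum of the others, and apply (B1). The dual statement is symmetric. The last assertion follows from (B1) and the unramified computation.
\end{proof}

We treat the real places together, using the index $\infty$. For $\alpha\in C_c^\infty(\R_{>0})$, write $\alpha(y)=\int_{(r)}\tilde\alpha(s)y^{-s/2}ds$, the integral being over $\operatorname{Re}s=r$.

\begin{lemma}\label{real}
For every $X>0$ there is $\varphi\in\cS(G_n(E_\infty))$ such that $\Omega(\varphi,t)=\mathcal K_\infty(t)$ for $|\det t|<X$. It vanishes at matrices with a zero leading principal minor at some $\tilde v$. For $\alpha$ supported in $(0,X)$ and $r\gg0$,
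\[
B_{\pi_\infty}\bigl(\alpha(|\det|)\varphi\bigr)=\int_{(r)}\tilde\alpha(s)Z_\infty(s)\,ds.
\]
The same holds for $\mathcal K'_\infty$ and $Z_\infty'$, on $|\det|>X^{-1}$ and with $r\ll0$.
\end{lemma}

\begin{proof}
Apply the Dixmier--Malliavin lemma to the action of $N_n(M)$ on smooth $\cS(\cX_n^+)$-valued functions of $k$, and to the vector $k\mapsto kf$. For $a\in T_n(L)$ this gives a finite sum
\[
\Omega(akf,t)=\sum_i\phi_i(a_1/a_2,\dots,a_{n-1}/a_n)\,\Omega(af_{i,k},t),
\]
with Schwartz functions $\phi_i$. Hence $\cO_1=\Omega(f^\sharp,\cdot)$, where
\[
f^\sharp=\sum_i\iint af_{i,k}\;\phi_i(a_1/a_2,\dots)\,\Phi(a_ne_nk)\,\chi_{1/2}(ak)\,\delta_1(a)^{-1}da\,dk.
\]
If $|\det A|$ is bounded above, then $\|a\|$ and $\|A\|$ are polynomially bounded in terms of $\|A[a]\|$, the $|a_j/a_{j+1}|$, and $|a_n|$. So $f^\sharp$ becomes a Schwartz function on $\cX_n^+$ after multiplication by a smooth cutoff that equals $1$ for $|\det|\leq X$ and vanishes for large $|\det|$. Let $\varphi$ match this function, with the support property noted after Theorem~\ref{FLO}.

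By Theorem~\ref{FLO}(2), and the same decomposition read backwards,
\[
B_{\pi_\infty}\bigl(\alpha(|\det|)\varphi\bigr)=\int_{N_n(L)\backslash G_n(L)}W_{\alpha(|\det|)\cdot gf}(1)\,\Phi(e_ng)\chi_{1/2}(g)\,dg.
\]
Now insert the Mellin expansion of $\alpha$ and use $(gf)_s=|\det g|_L^s\,gf_s$. The dual statement is symmetric.
\end{proof}

\begin{prop}\label{global}
For suitable $\Psi$, the products $Z(s)=\prod_vZ_v(s)$ and $Z'(s)=\prod_vZ_v'(s)$ extend to entire functions bounded in vertical strips, and
\[
Z'(s)=\eta(-1)^{\binom n2}\lambda^{n^2}Z(s).
\]
\end{prop}

\begin{proof}
Put $[N]=N_n(E)\backslash N_n(\A_E)$ and $\mathcal H=L^2(\R_{>0}G_n(E)\backslash G_n(\A_E))$. For $\varphi\in\cS(G_n(\A_E))$, define
\[
\Theta_\varphi(g)=\int_{[N]}\sum_{\gamma\in G_n(E)}\varphi(\tp u\gamma g)\theta_0(u)\,du,\qquad
\Wh(\Theta)=\int_{[N]}\Theta(u)\theta_0(u)\,du.
\]
Let $\Theta_\varphi^y\in\mathcal H$ be the restriction of $\Theta_\varphi$ to $|\det|=y$. It is a smooth vector, and its Sobolev norms decay rapidly as $y\to0$ or $y\to\infty$. On smooth vectors of fixed level, $\Wh$ is continuous for a Sobolev norm.

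Take $\varphi$ and $\varphi'$ to be the products of the functions in Lemmas~\ref{finite} and~\ref{real}. For an integral ideal $\nn$ of $F$, let $c_\nn$ and $c'_\nn$ be the corresponding products of the $c_j$ and $c_j'$. They act on $\mathcal H$ with norm at most $(\Nm\nn)^B$. Put
\[
Q_y=\sum_\nn c_\nn\Theta_\varphi^{y(\Nm\nn)^{-2}},\qquad Q'_y=\sum_\nn c'_\nn\Theta_{\varphi'}^{y(\Nm\nn)^{2}}.
\]
We keep $y$ in a compact set and take $X$ large in terms of this set and the finite data.

By the support property in Lemma~\ref{real}, only the open Bruhat cell contributes to the geometric expansion. Thus $\Wh(\Theta^1_{c_\nn\varphi})=\sum_{t\in T_n(E)}\Omega(c_\nn\varphi,t)$. Also $\Theta^1_{c_\nn\varphi}=c_\nn\Theta_\varphi^{(\Nm\nn)^{-2}}$. Grouping the terms by the ideal of $\Nm_{E/F}\det t$, we obtain
\[
\Wh(Q_1)=\sum_t\prod_v\mathcal K_v(t),\qquad \Wh(Q'_1)=\sum_t\prod_v\mathcal K'_v(t).
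\]

Let $S$ be a finite set of places outside which all data are unramified and $L$ is split. Let $z$ be a spherical Hecke operator outside $S$, supported on one value of $|\det|$. Apply $z$ to $f$, and dilate $f_\infty$ by a positive scalar so that the total shift of $|\det|$ is $y$. The data remain suitable. By Theorem~\ref{sum} and Lemma~\ref{finite},
\begin{equation}\label{hecke}
\Wh\Bigl(z\bigl(Q'_y-\eta(-1)^{\binom n2}\lambda^{n^2}Q_y\bigr)\Bigr)=0.
\end{equation}
The choice of $X$ does not depend on $z$, because the dilation compensates its shift.

These operators span a commutative $*$-algebra acting on the vectors of $\mathcal H$ that are spherical outside $S$. By multiplicity one and the classification theorem of Jacquet--Shalika \cite{JS}, its joint eigenspace with the eigenvalues of $\pi$ lies in $\pi$. By the spectral theorem, the projection $\pr$ onto this eigenspace is a strong limit of a bounded sequence in the algebra. The algebra commutes with archimedean derivatives, so the convergence holds in all Sobolev norms. We may therefore replace $z$ by $\pr$ in \eqref{hecke}. With $a(y)=\Wh(\pr Q_y)$ and $a'(y)=\Wh(\pr Q'_y)$, this gives
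\begin{equation}\label{aa}
a'(y)=\eta(-1)^{\binom n2}\lambda^{n^2}a(y).
\end{equation}

The distribution $\varphi\mapsto\int_0^\infty\Wh(\pr\Theta^y_\varphi)\,d^\times y$ is a nonzero Bessel distribution of $\pi$. By uniqueness of Whittaker functionals, we may normalize the $B_{\pi_v}$ so that it equals $\prod_vB_{\pi_v}$. Lemmas~\ref{finite} and~\ref{real} then give, for $r\gg0$,
\[
\int a(y)\alpha(y)\,d^\times y=\int_{(r)}\tilde\alpha(s)Z(s)\,ds,\qquad
\int a'(y)\alpha(y)\,d^\times y=\int_{(-r)}\tilde\alpha(s)Z'(s)\,ds.
\]
In particular, $a$ and $a'$ do not depend on $X$, and \eqref{aa} holds for all $y>0$.

A single $X$ computes $a(y)$ for all $y\leq1$, so $a$ decays rapidly at $0$. Likewise $a'$ decays rapidly at $\infty$. By \eqref{aa}, both decay rapidly at both ends. The integrals $\int a(y)y^{-s/2}d^\times y$ and $\int a'(y)y^{-s/2}d^\times y$ are the required continuations of $Z$ and $Z'$.
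\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We choose local data at the real places and at finitely many finite places, and use unramified data elsewhere.

Let $v$ be finite and not special. By Theorem~\ref{FLO}, the Whittaker model of the base change of $\pi_v$ is spanned by the $W_f$ with $f$ supported on one value $y$ of $|\det|$. For such $f$ we have $W_{f_s}=y^{-s/2}W_f$.

Let $v$ be real. By Theorem~\ref{FLO}(3), every Whittaker function is $W_f$ for some $f\in\cS(\cX_n^+)$. Dilation of $f$ by $b>0$ multiplies $W_f$ by a character $\omega(b)$. So $W_f$ depends only on $\int_0^\infty f(bA)\omega(b)^{-1}d^\times b$. We may therefore assume that $f(bA)=\omega(b)e^{-(\log b)^2}f(A)$ when $|\det A|=1$. Then $W_{f_s}=e^{n^2s^2/4}W_f$.

Let $v$ be special. By (B2), there is $\varphi$ supported in the open cell and on one value $y$ of $|\det|$, with $B_{\pi_v}(\varphi)=1$. Lemma~\ref{special}(2) gives admissible data with $\mathcal K_v=\Omega(\varphi,\cdot)$. For these data, $Z_v(s)=y^{-s/2}$.

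Now use the finite sums of Proposition~\ref{local} at the nonspecial places and expand their product. We obtain finitely many suitable data $\Psi^{(i)}$, and polynomials $q_i$ of degree at most $2$, such that
\[
\prod_{v\ \mathrm{not\ special}}L\bigl(\tfrac12+s,\As\pi_v\times\tau_v\bigr)=\sum_ie^{q_i(s)}Z^{(i)}(s).
\]
By Proposition~\ref{global}, this function is entire and of finite order in vertical strips.

Choose $i$ with $Z^{(i)}\neq0$, and let $S$ be large. Substitute \eqref{localFE} at the places of $S$ into the identity of Proposition~\ref{global}. The constant $\eta(-1)^{\binom n2}\lambda^{n^2}$ cancels, and $\prod_vC_v=1$. What remains is
\[
L^S(s,\As\pi\times\tau)=\prod_{v\in S}\gamma(s,\As\pi_v\times\tau_v,\psi^{-1})\cdot L^S(1-s,\As\pi^\vee\times\tau^\vee),
\]
which is \eqref{FE}.

Finally, let $v$ be special. If $\pi_v$ is tempered, the local factor has no pole with $\operatorname{Re}s>0$. If $\pi_v$ is unramified, the factor is $L(s+\frac12,\As\pi_v\otimes\mu)$. The exponents of $\pi_v$ are less than $\frac12$ in absolute value, so it has no pole with $\operatorname{Re}s\geq\frac12$. In either case the complete $L$-function is holomorphic for $\operatorname{Re}s\geq\frac12$. The same holds for the duals, so it is entire by \eqref{FE}. It has finite order in vertical strips and is bounded on vertical lines far to the right and left. The Phragm\'en--Lindel\"of principle finishes the proof.
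\end{proof}

\section{Proof of Theorem \ref{main1}}\label{s6}

Dieulefait \cite[Theorem~1.2]{Die} proved that a newform of weight at least $2$ lifts to a Hilbert newform over every totally real field, with the restricted Galois representations. By local--global compatibility \cite{Car,Tay}, the lift is the local base change at every place. Hence $\tau_K$ is cuspidal automorphic for every totally real $K\supset F$.

A primitive parameter occurs only at $2$ and is wildly ramified, so its conductor exponent is at least $3$. The newform therefore has no primitive component. The restriction of an induced or reducible two-dimensional parameter is again induced or reducible, so $\tau$ has none either. The special places of $\tau$ divide the level, and $\pi$ is unramified there. Theorem~\ref{main2} now applies. \qed

\section{Global Applications}\label{s7}

In rank $4$, the first case outside the Langlands--Shahidi method, the twisting form need not come from $\mathbb Q$.

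\begin{cor}
Let $n\leq4$ and assume \eqref{H}. Let $\tau$ be generated by a Hilbert cusp form over $F$ whose weights are at least $2$ and of equal parity. If $\tau$ has no primitive component, the conclusions of Theorem~\ref{main2} hold.
\end{cor}

\begin{proof}
A totally real extension $K/F$ of degree at most $4$ has a solvable totally real Galois closure. The Galois representation of $\tau$ is automorphic and irreducible over this closure, by cyclic base change. It is then automorphic over $K$ by solvable descent \cite[\S1]{BLGHT}.
\end{proof}

Tensor induction is transitive, so we also reach quartic Asai $L$-functions.

\begin{cor}
Let $E'/E/F$ be a tower of quadratic extensions of totally real fields. Let $\sigma$ be a unitary cuspidal representation of $\GL_2(\A_{E'})$ that is spherical at infinity and has cuspidal Asai transfer to $\GL_4(\A_E)$. Let $\tau$ be the base change of a cuspidal eigenform of level one. Then the degree $32$ function $L(s,\As_{E'/F}\sigma\times\tau)$ is entire and satisfies its functional equation.
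\end{cor}

\begin{proof}
The transfer exists by \cite{Ram,Kri} and is spherical at infinity. Apply Theorem~\ref{main1} to it.
\end{proof}

\end{document}
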